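\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\vW}{v^{\mathrm{Whit}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{pf}[1][Proof]{\begin{itemize}\item \textit{#1}:}{\ $\square$\end{itemize}}

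\begin{document}

\title[Local Action Profiles and Whitham Asymptotics for Benjamin-Ono]{Local Action Profiles and Whitham Asymptotics\\ for the Classical Periodic Benjamin-Ono Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moll proved that the dispersive action profile of bounded periodic data for the Benjamin-Ono equation converges to a convex profile in the small dispersion limit. We strengthen this theorem in two ways. First, we localize it in space, at every time and for all square-integrable data. The local limit is a profile of slopes $\pm1$ drawn by the multivalued solution of the Burgers equation, and the convex profile is its spatial average. Second, for all absolutely continuous data and all positive times, we prove that the solution is asymptotic in $L^2$ to the multi-phase wave attached to this local profile, with explicit phases. Away from caustics, the asymptotics are locally uniform for $C^1$ data and have error $O(\e)$ for smooth data. The last two statements also hold on the line, where they remove the rationality assumption from a theorem of Blackstone-Gassot-G\'erard-Miller.
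\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Statement of Results}

\noindent Let $v(x,t;\e)$ be the real solution on $\T=\R/2\pi\mathbb{Z}$ of the Benjamin-Ono equation
\begin{equation}\label{BO}
\partial_t v+v\partial_x v=\tfrac{\e}{2}|D|\partial_x v,\qquad v(x,0;\e)=v_0(x),
\end{equation}
where $D=-\ii\partial_x$, $0<\e\le1$, and $v_0$ does not depend on $\e$. By Molinet \cite{Molinet}, the flow is global and continuous on $L^2(\T)$. It conserves the $L^2$ norm and the mean $a=\int_\T v_0\frac{dx}{2\pi}$.

Moll \cite{Moll} encoded the conserved quantities of (\ref{BO}) in a piecewise-linear function, the dispersive action profile. He showed that multi-phase waves have profiles with finitely many gaps, and that the profile of bounded data becomes convex as $\e\to0$. His motivation was the prediction of Whitham modulation theory that $v$ is locally a multi-phase wave for small $\e$. We recall his setting in \S[\ref{Sdens}], localize his limit theorem in \S[\ref{Sfirst}], and state our proof of the prediction as Theorem [\ref{T2}] in \S[\ref{Ssecond}]. Earlier work is discussed in \S[\ref{Scomments}].

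\subsection{Dispersive Action Profiles: A Density for the Nazarov-Sklyanin Hierarchy}\label{Sdens}
Equip $L^2(\T)$ with the measure $\frac{dx}{2\pi}$. Let $H_\bullet$ be the closed span of $e_h=e^{\ii hx}$, $h\ge0$, and let $\Pi$ be the orthogonal projection onto $H_\bullet$. For real $v\in L^2(\T)$, the Lax operator
\[
L=-\e D+\Pi v\Pi
\]
is self-adjoint on $H_\bullet\cap H^1$ and has compact resolvent $R(u)=(u-L)^{-1}$. The Baker-Akhiezer function is $\Phi(u)=R(u)1$. Its mean $\Phi_0(u)=\langle R(u)1,1\rangle$ is conserved \cite{NS,GK}. The \textit{dispersive action profile} $f(c|v;\e)$ is the profile, in the sense of Kerov \cite{Kerov}, determined by
\[
-\partial_u\log\Phi_0(u)=\int_\R\frac{1-f'(c|v;\e)}{2}\,\frac{dc}{(u-c)^2}.
\]
Its regions of slope $-1$ and $+1$ are called bands and gaps. Theorem 1.4.3 of \cite{Moll} states that for bounded $v_0$ and $u\in\C\setminus\R$,
\begin{equation}\label{MollLimit}
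\lim_{\e\to0}\log\Phi_0(u)=\int_\T\log\Big[\frac1{u-v_0(x)}\Big]\frac{dx}{2\pi}.
\end{equation}
This is weak convergence to the \textit{convex action profile}, for which $\frac12(1-f'(c))$ is the normalized measure of $\{v_0>c\}$. To localize (\ref{MollLimit}) we use the following function of $x$.

\begin{definition} The Rayleigh density of $v$ is
\[
\cR(u,x|v;\e)=\frac{\Phi(u,x)\overline{\Phi(\bar u,x)}}{\Phi_0(u)}.
\]
\end{definition}
\noindent Its mean is $-\partial_u\log\Phi_0(u)$, so it is a spatial density for the dispersive action profile.

\subsection{Statement of First Result: Dispersive Action Profiles Converge Locally}\label{Sfirst}

\begin{definition} The local action profile at $(x,t)$ has slope $-1$ on
\[
\cB(x,t)=\{c\in\R:\ c<v_0(x-tc)\}
\]
and slope $+1$ elsewhere.
\end{definition}
\noindent At every time, the average over $x$ of the local action profiles is the convex action profile.

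\begin{theorem}\label{T1} Let $v_0\in L^2(\T)$ be real. For all $t\in\R$, $u\in\C\setminus\R$ and $\phi\in C(\T)$,
\begin{equation}\label{local}
\lim_{\e\to0}\int_\T\phi(x)\,\cR(u,x|v(\cdot,t;\e);\e)\,dx=\int_\T\phi(x)\int_{\cB(x,t)}\frac{dc}{(u-c)^2}\,dx.
\end{equation}
\end{theorem}

\begin{corollary}\label{C1} For every real $v_0\in L^2(\T)$, the limit \textnormal{(\ref{MollLimit})} holds, and for each $t$
\[
v(x,t;\e)\rightharpoonup\int_\R\big(1_{\cB(x,t)}(c)-1_{c<0}\big)dc\qquad\text{weakly in }L^2(\T).
\]
\end{corollary}
\noindent Moll's theorem is the case of bounded $v_0$ and $\phi=1$. The weak limit of $v$ was obtained for bounded data by M{\ae}hlen \cite{Maehlen}, who left the case of general $L^2$ data open.

\subsection{Statement of Second Result: Solutions are Modulated Multi-Phase Waves}\label{Ssecond}
We write the multi-phase waves of Dobrokhotov-Krichever \cite{DK} in the following form, which is justified in \S[\ref{Smulti}].

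\begin{definition}\label{DV} Let $s_0>s_1>\dots>s_{2n}$ and $\vec\theta\in\R^n$, and put $w_j=\prod_{l\ne j}|s_j-s_l|^{-1/2}$. Let $Q(c)=\prod_{i=1}^n(c-\mu_i)$ be the unique monic polynomial of degree $n$ such that
\begin{equation}\label{bandcond}
w_{2i-1}Q(s_{2i-1})=e^{\ii\theta_i}\,w_{2i-2}Q(s_{2i-2}),\qquad 1\le i\le n.
\end{equation}
The $n$-phase wave is $\cV(\vec s,\vec\theta)=\sum_{j=0}^{2n}s_j-2\Re\sum_{i=1}^n\mu_i$.
\end{definition}
\noindent For $n=0$ it is $s_0$. For $n=1$ it is the periodic traveling wave
\begin{equation}\label{onephase}
\cV=s_2+(s_0-s_1)\frac{1-b^2}{1-2b\cos\theta_1+b^2},\qquad b=\sqrt{\frac{s_1-s_2}{s_0-s_2}}.
\end{equation}

Let $v_0$ be continuous and $t>0$. The characteristics through $(x,t)$ start at the real zeros of
\[
p(y)=v_0(y)+\frac{y-x}{t}.
\]
We call $(x,t)$ \textit{non-caustic} if $p$ has a finite non-zero derivative at each zero. There is then an odd number of zeros $y_0<\dots<y_{2n}$, and $q(y)=p(y)/\prod_j(y-y_j)$ is continuous and positive. The branches $s_j=v_0(y_j)=(x-y_j)/t$ of the multivalued Burgers solution are the endpoints of
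\[
\cB(x,t)=(-\infty,s_{2n})\cup(s_{2n-1},s_{2n-2})\cup\dots\cup(s_1,s_0).
\]
Thus the local action profile is the Dobrokhotov-Krichever profile $f(c|\vec s)$ of \cite{Moll}, with $s_i^\uparrow=s_{2i}$ and $s_i^\downarrow=s_{2i-1}$.

\begin{definition} At a non-caustic point, the Whitham approximation is $\vW(x,t;\e)=\cV(\vec s,\vec\theta)$, where
\begin{align}
\theta_i&=\frac1\e\int_{y_{2i-2}}^{y_{2i-1}}p(y)\,dy+\frac\pi2+\alpha_{2i-2}-\alpha_{2i-1},\label{theta}\\
\alpha_j&=\frac1{2\pi}\int_{\sqrt\e}^\infty\log\Big[\frac{q(y_j+s)}{q(y_j-s)}\Big]\frac{ds}{s}.\label{alpha}
\end{align}
\end{definition}
\noindent Apart from the cutoff at $\sqrt\e$, which makes (\ref{alpha}) meaningful for rough data, these are the phases found by Blackstone-Gassot-G\'erard-Miller \cite{BGGM} for rational data on the line.

\begin{theorem}\label{T2} Let $v_0$ be real and absolutely continuous on $\T$.
\begin{itemize}
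\item[(i)] For every $t>0$, the point $(x,t)$ is non-caustic for almost every $x$, and
\[
\lim_{\e\to0}\|v(\cdot,t;\e)-\vW(\cdot,t;\e)\|_{L^2(\T)}=0.
\]
If $v_0\in H^1$, then also $v-\vW\to0$ for almost every $x$.
\item[(ii)] If $v_0\in C^1$, then $v-\vW\to0$ uniformly on compact sets of non-caustic points.
\item[(iii)] If $v_0\in C^\infty$ and the lower limit in \textnormal{(\ref{alpha})} is replaced by $0$, then $v-\vW=O(\e)$ uniformly on such sets.
\end{itemize}
\end{theorem}
\noindent There is no restriction on the time, the number of phases, or the shape of $v_0$. The proof also settles the problem, left open in \cite{BGGM}, of non-rational data on the line.

\begin{theorem}\label{T3} For \textnormal{(\ref{BO})} posed on $\R$, conclusion \textnormal{(ii)} holds for all real $v_0\in H^2(\R)$, and conclusion \textnormal{(iii)} holds for all real $v_0\in\bigcap_kH^k(\R)$.
\end{theorem}

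\subsection{Outline}
In \S[\ref{Slax}] we follow the Lax operator along the flow, and in \S[\ref{Slocal}] we prove Theorem [\ref{T1}]. In \S[\ref{Smulti}] we study $\cV$. In \S[\ref{SRH}] we express $v(x,t;\e)$ through a non-local Riemann-Hilbert problem on the line. In \S[\ref{SWH}] we reduce that problem to one unknown polynomial by a Wiener-Hopf factorization of $p$. In \S[\ref{Sproof}] we show that this polynomial satisfies (\ref{bandcond}) asymptotically, and deduce Theorems [\ref{T2}] and [\ref{T3}]. In \S[\ref{Sillus}] we give two illustrations.

\section{Lax Operators and Rayleigh Densities along the Flow}\label{Slax}

\noindent Write $L_t$ and $R_t$ for the Lax operator of $v(t)=v(\cdot,t;\e)$ and its resolvent, and $S$ for multiplication by $e^{\ii x}$ on $H_\bullet$. From $\e\|D\psi\|\le\|L_t\psi\|+\|v_0\|\|\psi\|_\infty$ and $\|\psi\|_\infty^2\le C\|\psi\|\|\psi\|_{H^1}$ we get
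\begin{equation}\label{elliptic}
\|\psi\|_{H^1}\le C\e^{-2}(\|L_t\psi\|+\|\psi\|).
\end{equation}

\subsection{Lax Operators: G\'erard's Unitary Equivalence}

\begin{proposition}\label{PW} \textnormal{[G\'erard \cite{Gerard}]} For real $v_0\in L^2(\T)$ and each $t$, there is a unitary $W$ on $H_\bullet$ with
\[
W1=1,\qquad WL_t=L_0W,\qquad WS=\Sigma W,\quad\text{where }\Sigma=e^{-\ii\e t/2}Se^{\ii tL_0}.
\]
In particular $W\Pi v(t)=WL_t1=\Pi v_0$.
\end{proposition}
\begin{pf} For $H^2$ data these identities are established in \S2 of \cite{Gerard}. In the notation there, take $u(\tau)=v(2\tau/\e)/\e$ and $W=e^{-\ii\tau L_{u_0}^2}U(\tau)^*$ at $\tau=\e t/2$. For $L^2$ data, approximate by smooth data. By continuity of the flow and (\ref{elliptic}), the resolvents at times $0$ and $t$ converge in norm. Since $We_h=\Sigma^h1$, the unitaries converge strongly to an isometry with the stated properties. It is onto because $L_0$ and $L_t$ have the same eigenvalues with the same finite multiplicities.
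\end{pf}

Call $u$ \textit{admissible} if $u\notin\R$, or if $v_0$ is bounded and $u\ge1+\sup v_0$. Then $u$ and $u+\e$ stay away from the spectrum of $L_t$. The identity $\e hR_t(u)e_h=e_h+R_t(u)\Pi((v-u)e_h)$, and the same identity at $u+\e$, give
\begin{equation}\label{Reh}
\|R_t(u)e_h\|+\|R_t(u+\e)e_h\|\le\frac{C_u}{1+\e h}.
\end{equation}

\subsection{Rayleigh Densities: A Local Trace Formula}

\begin{lemma}\label{Ltrace} For admissible $u$ and $\phi\in L^\infty(\T)$, with $T=\Pi\phi\Pi$ and $R=R_t$,
\[
\int_\T\phi\,\cR\,\frac{dx}{2\pi}=\e\Tr\big[TR(u)R(u+\e)\big].
\]
If $u\notin\R$, then $\|\cR\|_{L^1}\le1/|\Im u|$.
\end{lemma}
\begin{pf} For $\psi\in H_\bullet$, the vector $R(u)\psi-\langle\psi,\Phi(\bar u)\rangle\Phi(u)/\Phi_0(u)$ has mean zero, so it has the form $S\psi_1$. Apply $S^*(u-L)$ and use $S^*LS=L-\e$ to find $\psi_1=R(u+\e)S^*\psi$. Hence
\[
R(u)-SR(u+\e)S^*=\frac{\langle\,\cdot\,,\Phi(\bar u)\rangle\Phi(u)}{\Phi_0(u)}.
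\]
Multiply on the left by $T$ and sum the diagonal entries with $h\le N$. Since $S^*TS=T$, the left side gives
\[
\sum_{h<N}\langle T(R(u)-R(u+\e))e_h,e_h\rangle+\langle TR(u)e_N,e_N\rangle.
\]
Let $N\to\infty$ and use (\ref{Reh}). The $L^1$ bound follows from $\|\Phi(u)\|^2=\|\Phi(\bar u)\|^2=|\Im\Phi_0(u)|/|\Im u|$.
\end{pf}

\subsection{Rayleigh Densities: Compactness of Solutions}
We have $u(u\Phi(u)-1)=uR_t(u)\Pi v(t)$. By Proposition [\ref{PW}],
\begin{equation}\label{tight}
\sup_{t,\e}\|u(u\Phi(u)-1)-\Pi v(t)\|=\sup_\e\|(uR_0(u)-1)\Pi v_0\|\longrightarrow0
\end{equation}
as $u\to\infty$ along the imaginary axis, or along the positive axis if $v_0$ is bounded. Indeed, $\|uR_0(u)\|\le2$ for such large $u$, while for a polynomial $\psi$ we have $(uR_0(u)-1)\psi=R_0(u)L_0\psi=O(1/|u|)$ uniformly in $\e$. From now on we set
\[
\delta=\sqrt\e,\qquad\sigma=\e^6,\qquad Y=\sigma^{-4},\qquad v^\sigma=e^{-\sigma|D|}v.
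\]

\begin{lemma}\label{Lcompact} If $v_0$ is bounded, the functions $|v(\cdot,t;\e)|^2$ are uniformly integrable, and $\|v-v^\sigma\|_{L^2}\to0$ as $\e\to0$. If $v_0\in H^1$, then $\|v-v^\sigma\|_\infty\le C\e$ uniformly in $t$.
\end{lemma}
\begin{pf} By (\ref{tight}), it suffices to prove the first two claims with $v$ replaced by $\Phi(u)$ for a fixed real admissible $u$. The second then follows from (\ref{elliptic}). For the first, note that $|\Phi(u)|^2\le\cR$ and $0\le R(u+\e)\le R(u)\le1$. Splitting the range of $R(u)$ at frequency $N$, Lemma [\ref{Ltrace}] and (\ref{Reh}) give
\[
\int_A|\Phi(u)|^2\frac{dx}{2\pi}\le\e\|1_AR(u)\|_{\mathrm{HS}}^2\le C\e N|A|+\frac{C_u}{\e N}.
\]
Choosing $\e N\asymp|A|^{-1/2}$ proves uniform integrability. If $v_0\in H^1$, then $\|L_t\Pi v(t)\|=\|L_0\Pi v_0\|\le C$. By (\ref{elliptic}), $\|v-v^\sigma\|_\infty\le C\sigma^{1/2}\|v\|_{H^1}\le C\e$.
\end{pf}

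\section{Small Dispersion Limits of Rayleigh Densities}\label{Slocal}

\subsection{Convergence to Local Action Profiles} We conjugate by plane waves of frequency of order $1/\e$, which removes the Szeg\H{o} projection in the limit.

\begin{pf}[Proof of Theorem {[\ref{T1}]}]
By the $L^1$ bound and $\overline{\cR(u)}=\cR(\bar u)$, it suffices to take $\phi=e^{-\ii kx}$ with $k\ge0$. Lemma [\ref{Ltrace}] and Proposition [\ref{PW}] give
\begin{equation}\label{riemann}
\int_\T e^{-\ii kx}\cR\,\frac{dx}{2\pi}=\e\sum_{h\ge0}\big\langle R_0(u+\e)\Sigma^{*k}R_0(u)e_h,e_h\big\rangle.
\end{equation}
By (\ref{Reh}), the $h$th term is at most $C_u(1+\e h)^{-2}$ in modulus.

Let $\e\to0$ and $\e h\to\xi>0$. The self-adjoint operators $\bar e_hL_0\Pi e_h$ on $L^2(\T)$ converge on trigonometric polynomials to multiplication by $v_0-\xi$. Trigonometric polynomials are dense in $L^2((1+v_0^2)dx)$, so they form a core for this multiplication operator. Hence bounded continuous functions of these operators converge strongly \cite[Theorems VIII.20 and VIII.25]{RS}. Also $\bar e_h\Pi e_h\to1$ and $\bar e_hS^*\Pi e_h\to e^{-\ii x}$ strongly. By dominated convergence, (\ref{riemann}) tends to
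\[
\int_0^\infty\int_\T\frac{e^{-\ii k(y+t(v_0(y)-\xi))}}{(u-v_0(y)+\xi)^2}\,\frac{dy}{2\pi}\,d\xi.
\]
Substituting $c=v_0(y)-\xi$ and then $x=y+tc$ gives (\ref{local}).
\end{pf}

\subsection{Convex Action Profiles and Weak Limits} Both follow by letting $u\to\infty$.

\begin{pf}[Proof of Corollary {[\ref{C1}]}]
With $\phi=1$, (\ref{local}) says that $-\partial_u\log\Phi_0\to\int_\T(u-v_0)^{-1}\frac{dx}{2\pi}$, and the convergence is locally bounded in $u$. Integrate from $\pm\ii N$ to $u$ and let $N\to\infty$, using the uniform bound $|u\Phi_0(u)-1|\le\|v_0\|/|\Im u|$. This gives (\ref{MollLimit}).

Next let $u\to\ii\infty$. By (\ref{tight}), $u(u\cR-1)\to\Pi v+\overline{\Pi v}-a=v$ in $L^1$, uniformly in $\e$. The corresponding expression for the limit in (\ref{local}) is
\[
\int_\R\big(1_{\cB(x,t)}(c)-1_{c<0}\big)\frac{u^2\,dc}{(u-c)^2}.
\]
Since $\iint|1_{\cB(x,t)}(c)-1_{c<0}|\,dc\,dx=\int_\T|v_0|\,dx$, dominated convergence applies to it. This identifies the limit of $v$ against continuous functions, and $v$ is bounded in $L^2$.
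\end{pf}

\section{Multi-Phase Waves and Polynomial Interpolation}\label{Smulti}

\subsection{Multi-Phase Waves: Existence and Bounds} Let $k_i=s_{2i-2}-s_{2i-1}$ denote the band lengths.

\begin{lemma}\label{LQ} No non-zero polynomial of degree less than $n$ satisfies \textnormal{(\ref{bandcond})}. Hence the linear system defining $Q$ is invertible, with inverse bounded uniformly in $\vec\theta$ and locally uniformly in $\vec s$. Moreover,
\begin{equation}\label{four}
s_{2n}\le\cV(\vec s,\vec\theta)\le s_{2n}+4(s_0-s_{2n}).
\end{equation}
\end{lemma}
\begin{pf} We may assume $n\ge1$. If $\deg Q\le n$ and (\ref{bandcond}) holds, partial fractions give, for real $c$,
\begin{equation}\label{pf}
\frac{|Q(c)|^2}{\prod_j(c-s_j)}=\sum_j\frac{(-1)^jw_j^2|Q(s_j)|^2}{c-s_j}=\frac{m_0}{c-s_{2n}}+\sum_{i=1}^n\frac{k_im_i}{(c-s_{2i-2})(c-s_{2i-1})}
\end{equation}
with all $m_i\ge0$. If $\deg Q<n$, the left side is $O(c^{-3})$. This forces $m_0=0$ and $\sum k_im_i=0$, so $Q=0$. The bound on the inverse follows by compactness.

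For monic $Q$ of degree $n$, the coefficients of $c^{-1}$ and $c^{-2}$ give $m_0=1$ and $\cV=s_{2n}+\sum k_im_i$. At $c=s_{2n}-(s_0-s_{2n})$ the left side of (\ref{pf}) is non-positive, which yields $\sum k_im_i\le4(s_0-s_{2n})$.
\end{pf}

\subsection{Multi-Phase Waves: Identification with the Dobrokhotov-Krichever Formula}
Write $a_i=s_{2i-2}$ and $b_i=s_{2i-1}$. Define $Z_i>0$ and an $n\times n$ matrix $\mathbf M$ by
\[
Z_i^2=\frac{a_i-s_{2n}}{b_i-s_{2n}}\prod_{l\ne i}\frac{(a_i-a_l)(b_i-b_l)}{(a_i-b_l)(b_i-a_l)},\qquad \mathbf M_{il}=\frac{1_{i=l}\,Z_ie^{\ii\theta_i}-1}{a_i-b_l}.
\]
If $\overline{Q(\bar c)}=\prod_l(c-b_l)\cdot\big(1+\sum_l\frac{\zeta_l}{c-b_l}\big)$, then (\ref{bandcond}) reads $\mathbf M\zeta=\mathbf 1=(1,\dots,1)^T$, and $\cV=s_{2n}+\sum k_i+2\Re\sum\zeta_l$. Now take constant $\vec s$ and the linear phases $\theta_i=\theta_i^0-\frac{k_i}{\e}(x-\frac12(a_i+b_i)t)$. Then
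\[
\ii\e\,\partial_x\mathbf M=\operatorname{diag}(a_i)\mathbf M-\mathbf M\operatorname{diag}(b_i)+\mathbf 1\mathbf 1^T,
\]
so that $\cV=s_{2n}-\sum k_i-2\e\Im\partial_x\log\det\mathbf M$. This is the formula of \cite{DK}, with the sign conventions of \cite{BGGM}.

\section{A Non-Local Riemann-Hilbert Problem for Periodic Solutions}\label{SRH}

\noindent Let $\cH_\pm\subset L^2(\R)$ be the Hardy spaces of the upper and lower half-planes, with projections $\Pi_\pm$. From here on $v_0$ is absolutely continuous, $(x,t)$ stays in a compact subset of $\R\times(0,\infty)$, and $D=-\ii\partial_y$.

\subsection{Bloch-Floquet Unfolding} We pass from the torus to the line, where $p$ is defined.

\begin{proposition}\label{PRH} There exist $K\in\cH_+\cap H^1(\R)$ and $G\in1+\cH_-$ with $\|K\|_{L^2}\le C\sigma^{-1/2}$ such that
\begin{gather}
\big(p+\ii\sigma/t-\e D\big)K=G\quad\text{on }\R,\label{RH}\\
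v^\sigma(x,t;\e)=a-\frac{2Y}{t}\arg G(-\ii Y)+O(\e).\label{recover}
\end{gather}
\end{proposition}
\begin{pf} Put $x_\sigma=x-\ii\sigma$ and $\kappa=\sum_{h\ge0}e^{-\ii hx_\sigma}e_h$. Then $\kappa=1+e^{-\ii x_\sigma}S\kappa$, $\|\kappa\|\le C\sigma^{-1/2}$ and $\|L_t\kappa\|\le C\sigma^{-3/2}$. For $0\le\eta\le1$ set
\[
F_\eta=\exp\big(\ii\eta(tL_0-x_\sigma)-\ii\e t\eta^2/2\big)W\kappa.
\]
This path is continuous in $H^1(\T)$, and $\|\partial_\eta F_\eta\|\le C\sigma^{-3/2}$. By Proposition [\ref{PW}], $F_0=1+SF_1$. Define
\[
K(y)=-\ii t\int_0^1e^{\ii\eta y}F_\eta(y)\,d\eta,\qquad G(y)=1-\ii t\int_0^1e^{\ii\eta y}\big[(1-\Pi)(v_0F_\eta)\big](y)\,d\eta.
\]
The $h$th Fourier mode in these integrals fills the frequency interval $[h,h+1]$. By Plancherel, $K$ and $G$ lie in the stated spaces and $K$ obeys the stated bound. Integration by parts in $\eta$ gives
\[
yK=t(F_0-SF_1)-\ii t\int_0^1e^{\ii\eta y}\big(x_\sigma-tL_0+\e t\eta\big)F_\eta\,d\eta=x_\sigma K+t(\e D-v_0)K+tG,
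\]
which is (\ref{RH}).

Next, $G(-\ii Y)=1-\ii t\int_0^\infty b(\xi)e^{-\xi Y}d\xi$, where $b(h-\eta)=\langle v_0F_\eta,e^{-\ii hy}\rangle$ for $h\ge1$. We have $|b|\le C\sigma^{-1/2}$, and $|b'|\le C\sigma^{-3/2}$ on $[0,1]$. Finally,
\[
b(0)=\langle v_0(F_0-1),1\rangle=\langle\kappa,\Pi v(t)\rangle-a,\qquad\text{so}\qquad v^\sigma(x,t;\e)=a+2\Re b(0).
\]
Thus $G(-\ii Y)=1-\ii t\,b(0)/Y+O(\sigma^{1/2}/Y)$, and (\ref{recover}) follows.
\end{pf}

\section{Wiener-Hopf Factorization at Low Regularity}\label{SWH}

\subsection{Scales and Quadratic Variation}
We work along a sequence $\e\to0$, in one of two situations:
\begin{itemize}
\item[(A)] $(x,t)$ is a fixed non-caustic point;
\item[(B)] $v_0\in C^1$ and $(x,t)$ converges to a non-caustic point.
\end{itemize}
In both, $n$ is eventually constant, the zeros $y_j$ are bounded and separated, and $\beta_j=p'(y_j)$ satisfies $(-1)^j\beta_j\asymp1$. Also $p(y)/(y-y_j)\to\beta_j$ as $y\to y_j$, uniformly along the sequence. Put $\mathcal Z=\{y_0,\dots,y_{2n}\}$ and
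\[
\Delta(y)=\frac{\prod_j(y-y_j)}{t(1+y^2)^n},\qquad\gamma=\log\frac p\Delta=\log(tq)+n\log(1+y^2).
\]
Then $\Delta$ is Lipschitz, $|p|\asymp|\Delta|\asymp\dist(y,\mathcal Z)$, $\gamma$ is bounded and continuous, and
\begin{equation}\label{gamma}
|\gamma'|\le C\frac{1+|v_0'|}{\dist(y,\mathcal Z)},\qquad y\gamma(y)=tv_0(y)-x+\sum_jy_j+O\Big(\frac1{1+|y|}\Big).
\end{equation}
We use the scales
\[
\rho(y)=\delta+\dist(y,\mathcal Z),\qquad r=\rho/\delta\ge1,\qquad\ell=\e/\rho\le\delta.
\]
Each changes by at most a factor $2$ over a distance $\delta$. Here $\ell$ is the local wavelength of solutions of (\ref{RH}).

Let $\nu$ be the measure $|\gamma'|\,dy$ restricted to $\{\dist(y,\mathcal Z)>\delta\}$, plus an atom at each $y_j$ whose mass is the oscillation of $\gamma$ on $[y_j-\delta,y_j+\delta]$. With cells $I_m=[m\delta,(m+1)\delta)$, set
\[
\nu^*(y)=\nu([y-\delta,y+\delta]),\qquad\omega^2=\e^2+\sum_{m\in\mathbb Z}\nu(I_m)^2.
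\]
For $N\ge1$, the $\nu$-mass of an interval of length $N\delta$ and the oscillation of $\gamma$ on it are both at most $C\omega\sqrt N$. For large $|y|$, $\nu([y,y+1])\le C/|y|$.

\begin{lemma}\label{Lomega} In situation \textnormal{(B)}, $\omega\to0$. For each $t>0$ and almost every $x$, the point $(x,t)$ is non-caustic and $\omega\to0$ in situation \textnormal{(A)}.
\end{lemma}
\begin{pf} Let $V=1+|v_0'|$. Call $y$ \textit{good} if it is a Lebesgue point of $v_0'$ and
\[
\mathcal S(y)=\sup_{0<\delta\le1}\sum_m\Big(\frac{\int_{I_m}V}{\delta+\dist(y,I_m)}\Big)^{3/2}<\infty.
\]
We claim that almost every $y$ is good. Cells at distance at least $1$ from $y$ contribute $O(1)$, so we may cut $V$ off and assume $V\in L^1(\R)$. The Calder\'on-Zygmund decomposition at height $\lambda$ gives disjoint intervals $J$ with $\sum|J|\le\|V\|_{L^1}/\lambda$, $\int_JV\le2\lambda|J|$, and $V\le\lambda$ almost everywhere outside them. A cell meets at most two $J$ longer than $\delta$, and the rest of the cell carries mass at most $7\lambda\delta$. Therefore
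\[
\mathcal S(y)\le C\lambda^{3/2}\Big(1+\sum_J\frac{|J|^{3/2}}{\dist(y,J)^{3/2}}\Big).
\]
The integral of the last sum outside the tripled intervals is at most $C\sum|J|$. Letting $\lambda\to\infty$ proves the claim.

The locally absolutely continuous map $y\mapsto y+tv_0(y)$ sends null sets, and the set where its derivative vanishes, to null sets. So for almost every $x$, the point $(x,t)$ is non-caustic and all $y_j$ are good. In situation (B), all points are good, uniformly. In either case (\ref{gamma}) gives $\sum_m\nu(I_m)^{3/2}\le C$.

It remains to show that $\sup_m\nu(I_m)\to0$. The atoms tend to zero by continuity of $\gamma$ at $y_j$. Near $y_j$,
\[
\gamma'(y)=\frac{p'(y)-p(y)/(y-y_j)}{p(y)}+O(1).
\]
By the Lebesgue point property, the cells in a small fixed neighborhood of $y_j$ therefore have uniformly small mass. On the other cells $\nu(I_m)\le C\int_{I_m}V\to0$ uniformly.
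\end{pf}

\noindent From now on we assume $\omega\to0$.

\subsection{Regularized Wiener-Hopf Factors}
We smooth $\gamma$ at the variable scale $\ell$. Let $\gamma_1$ equal $\gamma(y_j-\delta)$ on $[y_j-\delta,y_j)$, equal $\gamma(y_j+\delta)$ on $[y_j,y_j+\delta]$, and equal $\gamma$ elsewhere. Then $|d\gamma_1|\le\nu$. Fix $0\le\varphi\in C_c^\infty(-1,1)$ with integral $1$. Put $\varphi_1(s)=\int_{-\infty}^s\varphi-1_{s\ge0}$ and
\[
\tilde\gamma(y)=\gamma_1(y)+\int\varphi_1\Big(\frac{y-y'}{\ell(y')}\Big)d\gamma_1(y').
\]
Then $\tilde\gamma$ is smooth, and
\begin{equation}\label{smooth}
\tilde\gamma'(y)=\int\varphi\Big(\frac{y-y'}{\ell(y')}\Big)\frac{d\gamma_1(y')}{\ell(y')},\qquad|\tilde\gamma-\gamma|(y)\le2\int1_{|y-y'|\le\ell(y')}\,d\nu(y').
\end{equation}
In particular $|\tilde\gamma-\gamma|\le C\omega$ and $|\tilde\gamma|\le C/(1+|y|)$. For $\Im z<0$ define
\[
g(z)=\exp\big(\Pi_-\tilde\gamma(z)\big)=\exp\Big(\frac1{2\pi\ii}\int\frac{\tilde\gamma(y)\,dy}{z-y}\Big).
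\]
Since $\log|g|^2$ is the Poisson integral of $\tilde\gamma$, we have $|g|\asymp1$, and $g^{-1}-1$ is bounded in $\cH_-$. On the real line put $\tilde p=\Delta e^{\tilde\gamma}=\Delta g\bar g$. The function $p-\tilde p$ is bounded.

\begin{lemma}\label{Lg} Let $\Lambda(y)=\int\frac{d\nu(y')}{|y-y'|+\ell(y')}$. Then $|p-\tilde p|\le C\e\Lambda$, and $|g'(z)|\le C\Lambda(\Re z)$ for $\Im z\le0$. Moreover,
\begin{gather}
\frac{g(y_j-\ii\delta)}{(y_j-\ii)^n}=\ii^n\sqrt{tq(y_j)}\,e^{\ii\alpha_j}+o(1),\label{gzero}\\
2Y\arg g(-\ii Y)=ta-x+\sum_jy_j+O(\e).\label{ginf}
\end{gather}
\end{lemma}
\begin{pf} The first bound follows from $|p-\tilde p|\le C\rho|\gamma-\tilde\gamma|$ and (\ref{smooth}). The second follows from (\ref{smooth}) and $|\Pi_-\varphi(z)|\le C/(1+|z|)$.

We have $|g(y_j-\ii\delta)|^2=e^{\gamma(y_j)}+o(1)$, which gives the modulus in (\ref{gzero}). For the arguments we use
\[
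\arg g(y-\ii d)=\frac1{2\pi}\int\frac{s\,\tilde\gamma(y+s)}{s^2+d^2}\,ds.
\]
At $y_j-\ii\delta$, replacing $\tilde\gamma$ by $\gamma$ costs at most $C\int r^{-2}d\nu\le C\omega$. Replacing the kernel by $1_{|s|>\delta}/s$ then costs $o(1)$, because the difference of the kernels is odd and $O(\delta^2(\delta+|s|)^{-3})$. Since
\[
\int_0^\infty\log\Big[\frac{1+(y+s)^2}{1+(y-s)^2}\Big]\frac{ds}s=2\pi\arctan y=2\pi\big(\arg(y-\ii)+\tfrac\pi2\big),
\]
we obtain (\ref{gzero}). Finally, $2Y\arg g(-\ii Y)$ is the Poisson integral of $y\tilde\gamma(y)$ at $-\ii Y$. By (\ref{smooth}), replacing $\tilde\gamma$ by $\gamma$ costs $O(Y^{-1}\log Y)$, and (\ref{gamma}) gives (\ref{ginf}).
\end{pf}

\subsection{Reduction to a Polynomial}

\begin{lemma}\label{LP} There is a monic polynomial $P$ of degree $n$ such that for $\Im z<0$,
\begin{equation}\label{GP}
G(z)=g(z)\Big(\frac{P(z)}{(z-\ii)^n}+E(z)\Big),\qquad E=\Pi_-\cE,\quad\cE=g^{-1}\big(p-\tilde p+\ii\sigma/t-\e D\big)K.
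\end{equation}
\end{lemma}
\begin{pf} By (\ref{RH}), $G/g-1=(\Delta\bar gK-1)+\cE$. The left side lies in $\cH_-$ and $\cE\in L^2$. Hence $(\frac{y-\ii}{y+\ii})^n(\Delta\bar gK-1)$ lies in $L^2\cap(y+\ii)\cH_+=\cH_+$. It follows that $\Pi_-(\Delta\bar gK-1)$ is the principal part at a pole of order at most $n$ at $\ii$. Apply $\Pi_-$ to the first identity.
\end{pf}

Let $\|P\|$ be the largest modulus of a coefficient of $P$, and set
\[
\cN=\delta\|K\|_\infty+\|P\|\in[1,\infty).
\]
We do not yet know that $\cN$ is bounded, so we measure all errors against it.

\begin{lemma}\label{LE} We have $YE(-\ii Y)=o(\cN)$. For $y\in\R$ and $d>0$, with $r$, $\ell$, $\nu^*$ evaluated at $y$,
\begin{align}
|E(y-\ii d)|&\le C\cN(\omega r^{1/4}+r\nu^*)(1+\ell/d)^{1/4},\label{Ebound}\\
|G(y-\ii d)|&\le C\cN(r^{1/4}+r\nu^*)(1+\ell/d)^{1/4}.\label{Gbound}
\end{align}
\end{lemma}
\begin{pf} Let $z=y-\ii d$ and write $E(z)$ as a Cauchy integral. Since $K$ and $DK$ lie in $\cH_+$, we may subtract $1$ from $g^{-1}$ in the term containing $\sigma$, and $g^{-1}(y)$ in the term containing $D$.

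By H\"older's inequality, the $\sigma$ term is at most $C\sigma\|K\|_\infty d^{-1/4}\le C\e\cN r^{1/4}(\ell/d)^{1/4}$. It is also at most $C\sigma\|K\|_{L^2}/d\le C\sigma^{1/2}/d$. These bounds suffice for (\ref{Ebound}) and for $z=-\ii Y$, respectively.

In the $D$ term, integrate by parts. Then use $|g^{-1}(y')-g^{-1}(y)|\le C|\int_y^{y'}\Lambda|$ and Fubini. Together with the $p-\tilde p$ term, this gives at most
\begin{equation}\label{kernel}
C\e\|K\|_\infty\int\frac{\Lambda(y')\,dy'}{|y'-z|}\le C\cN\int\frac\delta H\log\Big(2+\frac H{\min(\ell(y'),d)}\Big)d\nu(y'),
\end{equation}
where $H=|y-y'|+\ell(y')+d$. The integrand is decreasing in $H$, so $H$ may be replaced by any smaller positive number.

If $|y-y'|\le\delta$, use $H\ge\ell(y')\asymp\ell$. The integrand is then at most $Cr(1+\ell/d)^{1/4}$. If $|y-y'|=s\delta$ with $s\ge1$, use $H\ge s\delta$ and $r(y')\le2sr$. The integrand is then at most
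\[
s^{-1}\log\big(2+2s^2r(1+\ell/d)\big)\le Cs^{-1}\log(2s)\,r^{1/4}(1+\ell/d)^{1/4}.
\]
Cauchy-Schwarz over the cells proves (\ref{Ebound}), and (\ref{Gbound}) follows from (\ref{GP}).

For $z=-\ii Y$, use $H\ge|y'|+Y$. A bounded set has $\nu$-mass $O(\delta^{-1/2})$, and $\nu([y',y'+1])\le C/|y'|$ at infinity. So (\ref{kernel}) is $O(\cN\delta^{1/2}Y^{-1}\log^2Y)$.
\end{pf}

\section{Small Dispersion Asymptotics of Solutions}\label{Sproof}

\noindent Let $\Theta$ be a real primitive of $p$, and define the amplitude $A=\delta e^{-\ii\Theta/\e}K$. Then (\ref{RH}) becomes
\begin{equation}\label{ODE}
A'=-\frac\ii\delta e^{-\ii\Theta/\e}G-\frac\sigma{\e t}A.
\end{equation}
Fix $M\ge1$ and let $T_j=[y_j-M\delta,y_j+M\delta]$ be the \textit{turning intervals}. Outside their interiors, $r\ge M$ and $|p|\asymp\rho$. The remaining closed intervals are called \textit{gaps} if $p<0$ and \textit{bands} if $p>0$; under $c=(x-y)/t$ they correspond to those of the local action profile. We write $\mathfrak e$ for any quantity bounded by $(CM^{-3/4}+o(1))\cN$, where $C$ is independent of $M$ and $o(1)$ is taken at fixed $M$.

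\subsection{Amplitudes in Gaps, Bands, and Turning Intervals}

\begin{lemma}\label{Lgap} On every gap, $\sup|A|=\mathfrak e$.
\end{lemma}
\begin{pf} Fix $y$ in a gap. Put $\lambda=-p(y)$ and $d=\e/\lambda\asymp\ell(y)$. Then (\ref{RH}) reads
\[
\lambda(1+dD)K=\big(p-p(y)+\ii\sigma/t\big)K-G.
\]
Choose a smooth $\chi_0(\xi)$ equal to $(1+\xi)^{-1}$ for $\xi\ge0$ and to $0$ for $\xi\le-\frac12$. Choose $\chi_1\in C_c^\infty$ equal to $e^{-\xi}\chi_0$ for $\xi\le0$. Since $K\in\cH_+$ and $G\in1+\cH_-$,
\[
\lambda K=\chi_0(dD)\big[(p-p(y)+\ii\sigma/t)K\big]-\chi_1(dD)\big[G(\cdot-\ii d)\big].
\]
Both $\chi_0$ and $\chi_1$ lie in every $H^k$, so their convolution kernels have finite absolute moments of all orders. At $y'=y-sd$, the ratio $r(y')/r(y)$ and its inverse are at most $C(1+|s|)$. Hence, with $r=r(y)$, (\ref{Gbound}) and $p=\Delta e^\gamma$ give
\begin{align*}
|G(y'-\ii d)|&\le C\cN(r^{1/4}+\omega r)(1+|s|)^2,\\
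|p(y')-p(y)|&\le C|y'-y|+C\lambda|\gamma(y')-\gamma(y)|\le C\lambda(r^{-2}+\omega)(1+|s|).
\end{align*}
Evaluating the convolutions at $y$ yields $\delta|K(y)|\le C\cN(r^{-3/4}+\omega)$.
\end{pf}

\begin{lemma}\label{Lband} On a band with left endpoint $y_*$, $A(y)=e^{-\sigma(y-y_*)/\e t}A(y_*)+\mathfrak e$ uniformly in $y$.
\end{lemma}
\begin{pf} On the band define, for $k=0,1$,
\[
K_k(y)=\int_0^\infty\tau^ke^{-\tau(p(y)+\ii\sigma/t)}\,G(y-\ii\e\tau)\,d\tau.
\]
By (\ref{Gbound}), these functions are continuous and $|K_k|\le C\cN(r^{1/4}+r\nu^*)\rho^{-1-k}$. In particular $\delta K_0=\mathfrak e$. On $G(y-\ii\e\tau)$ the operator $\e D$ acts as $\partial_\tau$. Integrating by parts in $\tau$ gives, in the sense of distributions,
\[
(p+\ii\sigma/t-\e D)(K-K_0)=\ii\e p'K_1.
\]
Thus $\delta e^{-\ii\Theta/\e}(K-K_0)$ solves (\ref{ODE}) with $G$ replaced by $\ii\e p'K_1$. It suffices to show that $\delta\int|p'K_1|=\mathfrak e$. We have $|p'|/\rho\le C(|\gamma'|+1/\rho)$. By Cauchy-Schwarz over the cells meeting the band,
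\[
\delta\int|p'K_1|\,dy\le C\cN\int\Big(|\gamma'|+\frac1\rho\Big)\big(r^{-3/4}+\nu^*\big)dy\le C\cN(\omega+M^{-1/2})(M^{-1/4}+\omega),
\]
as required.
\end{pf}

\begin{lemma}\label{Lturn} Let $G_j=\ii^n\sqrt{tq(y_j)}\,e^{\ii\alpha_j}P(y_j)$. Uniformly for $y\in T_j$,
\[
A(y)=A(y_j-M\delta)-\ii G_je^{-\ii\Theta(y_j)/\e}\int_{-M}^{(y-y_j)/\delta}e^{-\ii\beta_js^2/2}ds+o(\cN).
\]
\end{lemma}
\begin{pf} On $T_j$ we have $\delta\Lambda\le C_M\omega$. By Lemma [\ref{Lg}], (\ref{GP}) and (\ref{Ebound}),
\[
|G(y-\ii d)-G_j|\le o(\cN)(\delta/d)^{1/4},\qquad y\in T_j,\quad0<d\le\delta.
\]
Moving the contour to depth $\delta$ shows that the integral of $G-G_j$ over any subinterval of $T_j$ is $o(\delta\cN)$. The function $e^{-\ii\Theta/\e}$ has variation at most $CM^2$ on $T_j$. After an integration by parts, we may therefore replace $G$ by $G_j$ when integrating (\ref{ODE}), at a cost $o(\cN)$. The damping term is also $o(\cN)$. Finally, $(\Theta(y_j+\delta s)-\Theta(y_j))/\e=\beta_js^2/2+o(1)$ uniformly for $|s|\le M$.
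\end{pf}

\subsection{Solutions are Modulated Multi-Phase Waves} The amplitude created at one end of a bounded band has to be cancelled at the other end. This is the origin of (\ref{bandcond}).

\begin{proposition}\label{Pmain} In situation \textnormal{(A)} or \textnormal{(B)}, if $\omega\to0$, then $\cN$ is bounded and $v^\sigma-\vW\to0$ at $(x,t)$.
\end{proposition}
\begin{pf} Traverse the line from left to right, starting in the unbounded gap. The Fresnel integrals in Lemma [\ref{Lturn}] are bounded independently of $M$. So Lemmas [\ref{Lgap}], [\ref{Lband}] and [\ref{Lturn}] give
\begin{equation}\label{Abound}
\delta\|K\|_\infty\le C\|P\|+\mathfrak e.
\end{equation}
The Fresnel integral over $[-M,M]$ equals $\sqrt{2\pi/|\beta_j|}\,e^{-\ii(-1)^j\pi/4}+O(1/M)$, and $q(y_j)=|\beta_j|t^{-2n}w_j^2$. Hence the increment of $A$ across $T_j$ is
\begin{equation}\label{increment}
-\ii^{n+1}\sqrt{2\pi}\,t^{1/2-n}\,w_jP(y_j)\exp\ii\Big(\alpha_j-\frac{\Theta(y_j)}\e-(-1)^j\frac\pi4\Big)+\mathfrak e.
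\end{equation}
By Lemmas [\ref{Lgap}] and [\ref{Lband}], the increments across $T_{2i-2}$ and $T_{2i-1}$ sum to $\mathfrak e$. With $\theta_i$ as in (\ref{theta}), this says
\begin{equation}\label{approxband}
w_{2i-1}P(y_{2i-1})=e^{\ii\theta_i}w_{2i-2}P(y_{2i-2})+\mathfrak e,\qquad1\le i\le n.
\end{equation}
By Lemma [\ref{LQ}], the monic polynomial $Q_\e(c)=(-t)^{-n}P(x-tc)$ satisfies $\|Q_\e-Q\|=\mathfrak e$, and $\|Q\|\le C$. Together with (\ref{Abound}), this gives
\[
\cN\le C+(CM^{-3/4}+o(1))\cN.
\]
Taking $M$ large shows that $\cN$ is bounded. Since $M$ is arbitrary, it follows that $\|Q_\e-Q\|\to0$.

Let $z_i$ be the roots of $P$. By (\ref{GP}) and Lemma [\ref{LE}],
\[
Y\arg G(-\ii Y)=Y\arg g(-\ii Y)-\Re\sum_iz_i+o(1).
\]
Inserting this and (\ref{ginf}) in (\ref{recover}) gives
\begin{equation}\label{final}
v^\sigma=\sum_j\frac{x-y_j}t-2\Re\sum_i\frac{x-z_i}t+o(1).
\end{equation}
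The numbers $(x-z_i)/t$ are the roots of $Q_\e$, so the right side is $\cV(\vec s,\vec\theta)+o(1)$.
\end{pf}

\begin{pf}[Proof of Theorem {[\ref{T2}]}, parts (i) and (ii)]
By Lemma [\ref{Lomega}] and Proposition [\ref{Pmain}], $v^\sigma-\vW\to0$ for almost every $x$. By Lemma [\ref{Lcompact}], $v-\vW\to0$ in measure, and almost everywhere if $v_0\in H^1$. The functions $|v|^2$ are uniformly integrable, and $\vW$ is uniformly bounded by (\ref{four}). Vitali's theorem gives convergence in $L^2$. If (ii) failed, it would fail along a sequence in situation (B), contradicting Proposition [\ref{Pmain}] and Lemma [\ref{Lcompact}].
\end{pf}

\subsection{Rate of Convergence for Smooth Data} Once $\cN$ is known to be bounded, smoothness improves every error to $O(\e)$.

\begin{pf}[Proof of Theorem {[\ref{T2}]}, part (iii)]
It suffices to argue along a sequence in situation (B). By Proposition [\ref{Pmain}] and (\ref{Gbound}), $\delta\|K\|_\infty\le C$ and $|G(y_0-\ii d)|\le C$ for $d\ge1$.

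Now $\gamma$ is bounded in every $H^k(\R)$. We repeat Lemma [\ref{LP}] with $\tilde\gamma=\gamma$, keeping the names $g,P,E$. Then $g^{-1}-1$ is bounded in every $H^k$, and
\[
E=\Pi_-\cE^\circ,\qquad\cE^\circ=(g^{-1}-1)(\ii\sigma/t-\e D)K,\qquad\|\cE^\circ\|_{H^{-1}}\le C\delta.
\]
Evaluating (\ref{GP}) at $n+1$ points $y_0-\ii d$ shows that $P$ is bounded. The identity
\[
\Delta\bar gK=\frac P{(y-\ii)^n}-(\ii\sigma/t-\e D)K-\Pi_+\cE^\circ
\]
extends analytically to heights $0<d\le\frac12$. There the right side is $O(d^{-3/2})$ and $|\Delta|\ge cd(1+|y|)$. Hence $\|K(\cdot+\ii d)\|_{L^2}\le Cd^{-5/2}$, which implies $\|K\|_{H^{-3}}\le C$. For $\xi\ge0$ and every $k$ we then have
\[
|\widehat E(-\xi)|\le C\e\int_0^\infty\big|\widehat{(g^{-1}-1)}(-\xi-\eta)\big|(1+\eta)|\widehat K(\eta)|\,d\eta\le C_k\e(1+\xi)^{-k}.
\]
So $E$ and all its derivatives are $O(\e)$ on $\R$, and $YE(-\ii Y)=O(\e)$. With lower limit $0$ in (\ref{alpha}), formula (\ref{gzero}) holds exactly for $g(y_j)$. Thus $G(y_j)=G_j+O(\e)$.

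Let $\chi\in C_c^\infty$ be real, equal to $1$ near $[y_{2i-2},y_{2i-1}]$, and supported between the neighboring zeros of $p$. By (\ref{RH}),
\[
\int\chi e^{-\ii\Theta/\e}G\,dy=\int\big(\e D\chi+\ii\sigma\chi/t\big)e^{-\ii\Theta/\e}K\,dy.
\]
Since $p<0$ on the support of $\chi'$, non-stationary phase gives $\|\Pi_+(\chi'e^{\ii\Theta/\e})\|_{L^2}=O(\e^\infty)$. As $K\in\cH_+$, the right side is $O(\e^5)$. Stationary phase on the left produces the terms (\ref{increment}) and yields (\ref{approxband}) with error $O(\e)$. Hence $\|Q_\e-Q\|=O(\e)$, and (\ref{final}) also holds with error $O(\e)$.
\end{pf}

\subsection{Non-Rational Data on the Line} Here no unfolding is needed.

\begin{pf}[Proof of Theorem {[\ref{T3}]}]
Set $a=0$ and let $L_t=-\e D+\Pi_+v(t)\Pi_+$ on $\cH_+$. Write $I_+\psi=\widehat\psi(0^+)$, and let $X^*\psi=y\psi+I_+\psi/2\pi\ii$ be the adjoint of multiplication by $y$. For $v_0\in H^2(\R)$, \S3 of \cite{Gerard} provides, with the same rescaling as before, a unitary $W$ such that
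\[
WL_t=L_0W,\quad W\Pi_+v(t)=\Pi_+v_0,\quad WX^*=(X^*+tL_0)W,\quad I_+W=I_+.
\]
The bound $\|v-v^\sigma\|_\infty\le C\e$ follows as in Lemma [\ref{Lcompact}].

The function $\kappa=t/(y-x_\sigma)$ lies in $H^1$ and satisfies $X^*\kappa=y\kappa-t=x_\sigma\kappa$. So $K=W\kappa$ lies in $H^1$, has norm $O(\sigma^{-1/2})$, and solves $yK-t+tL_0K=x_\sigma K$. This is (\ref{RH}) with $G=1+\Pi_-(v_0K)$. It also gives $\|yK-t\|_{L^2}\le C\sigma^{-3/2}$. For $0\le\xi\le1$, therefore,
\[
|\widehat{v_0K}(-\xi)-\widehat{v_0K}(0)|\le\|v_0\|_{L^2}\|\min(2,|\xi y|)K\|_{L^2}\le C\sigma^{-3/2}\xi^{1/2}.
\]
By Cauchy's formula, $\widehat{v_0K}(0)=\langle\kappa,\Pi_+v(t)\rangle=-2\pi\ii t\,\overline{\Pi_+v(t)(x+\ii\sigma)}$. Inserting these facts in $G(-\ii Y)=1+\frac1{2\pi}\int_0^\infty\widehat{v_0K}(-\xi)e^{-\xi Y}d\xi$ gives (\ref{recover}).

In situation (B), the rest of the proof uses only three properties of $v_0$: it is bounded, its derivative is bounded and continuous, and its Poisson integral at $-\ii Y$ is $a+O(\e)$. Part (iii) also uses bounds on all higher derivatives. These properties hold under the present hypotheses.
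\end{pf}

\section{Illustration of Results and Dispersive Shock Waves}\label{Sillus}

\subsection{Sinusoidal Initial Data}
Take $v_0=2\cos x$, the example of \S7 in \cite{Moll}. The caustic points are $x=y+2t\cos y$ with $2t\sin y=1$, so they appear at $t=\frac12$. The leading part of (\ref{theta}) is
\[
\frac1\e\Big[2\sin y+2t\cos^2y\Big]_{y_{2i-2}}^{y_{2i-1}}.
\]
Just after breaking, the solution between the two caustics is (\ref{onephase}) up to $O(\e)$. The oscillatory zones later overlap and the number of phases grows linearly in $t$. Theorem [\ref{T2}] applies at each of these times.

\subsection{Amplitudes of Dispersive Shock Waves}
In \S8 of \cite{Moll}, the fourfold amplification of the maximum seen in simulations is explained conditionally on the Whitham approximation. Away from caustics, Theorem [\ref{T2}] and (\ref{four}) give an unconditional bound. For $v_0\in C^1(\T)$, uniformly on compact sets of non-caustic points,
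\[
\inf v_0-o(1)\le v(x,t;\e)\le\inf v_0+4(\sup v_0-\inf v_0)+o(1).
\]

\section{Comments on Results and Comparison with Previous Results}\label{Scomments}

\subsection{Comments on Action Profiles and Weak Limits}
The proof of (\ref{MollLimit}) in \cite{Moll} passes to the Toeplitz operator $\Pi v_0\Pi$ and applies Szeg\H{o}'s theorem. For unbounded $v_0$ this operator need not be essentially self-adjoint, which is the obstruction noted in \cite{Maehlen}. The trace in (\ref{riemann}) avoids it. The averaged form of Lemma [\ref{Ltrace}] is equivalent to the product formulas for $\Phi_0$ in \cite{Moll,GK}. The use of conserved spectral data for compactness, as in (\ref{tight}), is in the spirit of Killip-Laurens-Vi\c{s}an \cite{KLV}.

The weak limit of $v$ was found by Miller-Xu \cite{MX1} for soliton ensembles on the line, and they treated higher conserved densities in that setting in \cite{MX2}. General data on the line were treated by G\'erard \cite{GerardZD} and Chen \cite{Chen}. On the torus, Gassot \cite{Gassot1,Gassot2} obtained weak limits and asymptotics of Lax eigenvalues for classes of bell-shaped data, before the work of M{\ae}hlen \cite{Maehlen}.

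\subsection{Comments on Strong Asymptotics}
The multi-phase modulation theory for (\ref{BO}) is due to Dobrokhotov-Krichever \cite{DK}. The closest rigorous result is that of \cite{BGGM}; see also the survey \cite{GGM}. It gives an $O(\e)$ error for rational data on the line, away from the points where $p$ has a multiple real or complex zero. It gives convergence in $L^2$ at times when there is at most one phase. The proof applies steepest descent to a determinant formula available for rational data. Theorem [\ref{T3}] removes both rationality and the condition on complex zeros. On the torus, we know of no earlier strong asymptotics past the breaking time.

Our starting point is the unitary equivalence behind G\'erard's explicit formula \cite{Gerard}. Equation (\ref{RH}) has the form of the Bock-Kruskal spectral problem \cite{BK}, with a linear term added to the potential. The sum over $J$ in Lemma [\ref{Lomega}] is a classical Marcinkiewicz integral \cite{Stein}.

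\subsection{Comments on Caustics and Discontinuous Data}
We do not obtain pointwise asymptotics on the caustics. For rational data on the line these were found by Blackstone-Miller-Mitchell \cite{BMM}. Theorem [\ref{T2}] also does not cover data of bounded variation whose derivative has a singular part. For such data, $p$ can change sign with infinite slope for a set of $x$ of positive measure, and Lemma [\ref{Lturn}] does not apply. Theorem [\ref{T1}] still identifies the local action profile in that case, but we do not determine the waveform or its phases.

\end{document}
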